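\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bp}{\overline{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Hilbert--Schmidt stability of surface groups]{\textsc{Approximately flat bundles over Riemann surfaces and the Hilbert--Schmidt stability of surface groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a time-discrete form of Donaldson's heat flow, we prove that the fundamental group of a closed orientable surface of genus at least two is Hilbert--Schmidt stable. Unitary matrices which satisfy the surface relation up to an error $\delta$ lie within $C\sqrt{\delta}\log(4/\delta)$ of an exact solution of the same size, where $C$ depends only on the genus. The exponent $1/2$ is optimal.
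\end{abstract}

\section{Introduction}

Let
$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]=1\rangle$$
be the fundamental group of a closed orientable surface of genus $g$. The normalized Schatten norms of an $r\times r$ matrix $Y$ are $\|Y\|_{(p)}=\big(\frac1r\tr (Y^*Y)^{p/2}\big)^{1/p}$, and $\|\cdot\|_{(2)}$ is the normalized Hilbert--Schmidt norm. For $\rho=(A_1,B_1,\dots,A_g,B_g)$ and $\rho'$ in $U(r)^{2g}$, put
\begin{gather*}
W(\rho)=[A_1,B_1]\cdots[A_g,B_g],\qquad \df(\rho)=\|W(\rho)-I\|_{(1)},\\
\dist(\rho,\rho')=\max_i\big\{\|A_i-A_i'\|_{(2)},\ \|B_i-B_i'\|_{(2)}\big\}.
\end{gather*}
The group $\Gamma_g$ is called \emph{Hilbert--Schmidt stable} if for each $\epsilon>0$ there is $\delta>0$ with the following property: for every $r$, each $\rho\in U(r)^{2g}$ with $\|W(\rho)-I\|_{(2)}<\delta$ is within distance $\epsilon$ of some $\rho'\in U(r)^{2g}$ with $W(\rho')=I$. For a fixed $r$ this follows from compactness, so the issue is uniformity in $r$. The same definition applies to any finitely presented group; see \cite{Th} for its role in the approximation theory of groups. In the weaker notion of \emph{flexible} stability, $\rho'$ may have dimension up to $(1+\epsilon)r$.

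For $g=1$ one is asking about almost commuting matrices, and stability holds (\cite{Gl,HS}, see also \cite{FK}). Hadwin and Shulman \cite{HS} proved it more generally for virtually abelian groups and for one-relator groups with nontrivial center. It fails for infinite hyperlinear groups with property (T) (\cite{BL}) and for the product of two nonabelian free groups (\cite{Io}).

None of these results applies to $\Gamma_g$ with $g\geq2$. For this group, stability in the operator norm fails by an example of Kazhdan \cite{Ka}. Lazarovich, Levit and Minsky \cite{LLM} proved flexible stability for permutations. For unitary matrices, Willett \cite{Wi} and Fournier-Facio and Willett \cite{FW} obtained forms of stability in which one first adds an auxiliary representation of uncontrolled dimension. To the best of our knowledge, the Hilbert--Schmidt stability of $\Gamma_g$ has remained open, even in the flexible sense. We establish it, with no change of dimension and with an almost optimal rate.

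\begin{thm}\label{main}
For every $g\geq2$ there is a constant $C_g$ with the following property. Let $r\geq1$, $0<\delta\leq2$, and let $\rho\in U(r)^{2g}$ satisfy $\df(\rho)\leq\delta$. Then there is $\rho'\in U(r)^{2g}$ such that
$$W(\rho')=I\qquad\text{and}\qquad \dist(\rho,\rho')\leq C_g\sqrt{\delta}\,\log(4/\delta).$$
\end{thm}

\begin{cor}\label{cor}
Let $g\geq2$. The group $\Gamma_g$ is Hilbert--Schmidt stable, and it is stable for each norm $\|\cdot\|_{(p)}$ with $1\leq p<\infty$. Every homomorphism from $\Gamma_g$ to the unitary group of a tracial ultraproduct of matrix algebras lifts to a sequence of representations. In particular, its trace is a pointwise limit of normalized characters of finite dimensional unitary representations.
\end{cor}

The factor $\sqrt\delta$ cannot be replaced by a higher power of $\delta$, already for $r=2$; see the end of section 3. We do not know whether the logarithm is needed.

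An approximate solution $\rho$ defines an approximately flat Hermitian holomorphic bundle over a Riemann surface. Our starting point is the method by which Nie and Zhang \cite{NZ} study semistable Higgs bundles with vanishing Chern numbers. They fix the holomorphic structure and move the metric by Donaldson's heat flow until the curvature is small. They then obtain exact conclusions from the fact that norms of holomorphic sections of an approximately flat bundle are almost subharmonic. We use both ingredients, replacing the flow by one implicit time step, which is the perturbed equation of Uhlenbeck and Yau \cite{UY}.

The new difficulty is that the connection may travel far, even for a semistable bundle, because the metric may degenerate. To prevent this we first perturb the holomorphic structure slightly, choosing the perturbation by a maximum principle for Donaldson's functional. At the maximum, a degenerate metric would produce more holomorphic sections than the sub-mean value inequality on a hyperbolic disc allows. This is where $g\geq2$ is used. The general idea of taming a condition number by a small perturbation appears, with random perturbations, in the work of \'Sniady \cite{Sn} on the Brown measure and of Kwok, Lau, Lee and Ramachandran \cite{KLLR} on operator scaling.

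Section 2 contains the facts we need about the perturbed equation, together with the sub-mean value inequality. Theorem \ref{main} and its corollary are proved in section 3.

\section{Preliminaries}

Fix a compact Riemann surface $X$ of genus $g\geq2$ with its hyperbolic metric. Let $\omega$ be the area form, so that $\Vol(X)=4\pi(g-1)$. Let $d(x,y)$ be the distance and $\Delta\leq0$ the Laplacian. Integrals of functions are taken against $\omega$ unless another measure is shown. For an endomorphism $Y$ of a Hermitian space, $|Y|_{\op}$, $|Y|$ and $|Y|_{\tr}$ are the operator, Hilbert--Schmidt and trace norms, none of them normalized. We write $\|\cdot\|$ for $L^2$ norms. If $Y$ is self-adjoint, $Y_\pm=\max(\pm Y,0)$.

For a holomorphic bundle $(E,\bp)$ with a Hermitian metric $H$, let $\nabla_H=\partial_H+\bp$ be the Chern connection and put $K_H=\ii\Lambda_\omega F_H$. A local holomorphic section $\phi$ satisfies
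\begin{equation}\label{boch}
\tfrac12\Delta|\phi|^2\geq-\langle K_H\phi,\phi\rangle,\qquad
\tfrac12\Delta\log|\phi|^2\geq-\frac{\langle K_H\phi,\phi\rangle}{|\phi|^2},
\end{equation}
with equality at points where $\nabla_H\phi=0$. The second formula is used where $\phi\neq0$.

A \emph{radial frame} at $x$ is a unitary frame obtained by parallel transport along the geodesics issuing from $x$. In such a frame the connection matrix has operator norm at most $C\,d(x,\cdot)\sup|K_H|_{\op}$, with $C$ independent of the rank.

Fix a metric $H_0$ and write any other metric as $H=H_0e^s$, with $s$ self-adjoint. The operator $S=[s,\cdot\,]$ on $\End(E)$ is self-adjoint for both metrics. Its eigenvalues are the differences $s_i-s_j$ of the eigenvalues of $s$, and $\langle\phi,\psi\rangle_H=\langle e^S\phi,\psi\rangle_{H_0}$. We also use a third, continuous, metric on $\End(E)$:
$$|\phi|_\flat^2=\langle e^{-S_+}\phi,\phi\rangle_H=\langle\min(1,e^S)\phi,\phi\rangle_{H_0}.$$
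It is bounded above by both $|\phi|^2_{H_0}$ and $|\phi|_H^2$.

Let $\lambda>0$. One implicit step of length $1/\lambda$ for Donaldson's heat flow $H^{-1}\dot H=-K_H$ is the equation
\begin{equation}\label{UY}
K_H+\lambda s=0.
\end{equation}
With $H_\theta=H_0e^{\theta s}$, it is the Euler--Lagrange equation of
$$\mathcal M(H)=\int_0^1\!\!\int_X\tr(sK_{H_\theta})\,d\theta+\frac\lambda2\|s\|^2 .$$
The first term is Donaldson's functional. It is convex along geodesics in the space of metrics, and
\begin{equation}\label{conv}
\frac{d}{d\theta}\int_X\tr(sK_{H_\theta})=\int_X\langle e^{\theta S}\bp s,\bp s\rangle_{H_0}
\end{equation}
(see \cite{Do85,Si}). The following proposition is essentially contained in \cite{UY}; see also \cite[Chapter 3]{LT}.

\begin{prop}\label{exist}
Equation \eqref{UY} has a unique smooth solution $H$, and it depends smoothly on $\bp$ in finite dimensional families. It satisfies
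\begin{gather}
\lambda\sup|s|_{\op}\leq\sup|K_{H_0}|_{\op},\qquad
-\frac{\|K_{H_0}\|^2}{2\lambda}\leq\mathcal M(H)\leq0,\label{c0}\\
\big\|e^{s/2}\circ\nabla_H\circ e^{-s/2}-\nabla_{H_0}\big\|^2_{H_0}\leq\frac12\Big|\int_X\tr(sK_{H_0})\Big|.\label{move}
\end{gather}
\end{prop}

\begin{proof}
Let $H$ be a solution. Suppose that the largest eigenvalue of $s$ attains its maximum $\mu$ at $x$. Extend an eigenvector to a local holomorphic section $\phi$ with $\nabla_{H_0}\phi(x)=0$. The function $\log(|\phi|_H^2/|\phi|_{H_0}^2)$ has a maximum at $x$, so \eqref{boch} gives $\lambda\mu\leq|K_{H_0}(x)|_{\op}$. The same argument on $E^*$ bounds the smallest eigenvalue. This proves the first part of \eqref{c0}.

The linearization of \eqref{UY} at a solution, in the variable $\zeta=e^{-s}\delta(e^s)$, is
$$\zeta\longmapsto\bp^{*H}\bp\zeta+\lambda\frac{S}{e^S-1}\zeta;$$
it is computed in the proof of Proposition \ref{levi} below. This operator is elliptic and positive, hence invertible.

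For existence we apply the continuity method to the background metric. Any metric $H$ solves \eqref{UY} for the background $He^{K_H/\lambda}$, and we join that background to $H_0$ by a path. Openness follows from the invertibility above. Closedness follows from the bound on $s$ and the higher order estimates of \cite{UY} (or \cite[Lemma 6.4]{Si}).

The function $\tr s^2$ is the squared distance from $H_0$ in a symmetric space of nonpositive curvature. Thus $\mathcal M$ is strictly convex along geodesics, and the solution is the unique minimizer. The implicit function theorem now gives smooth dependence. Also $\mathcal M(H)\leq\mathcal M(H_0)=0$, while \eqref{conv} gives
$$\mathcal M(H)\geq\int_X\tr(sK_{H_0})+\frac\lambda2\|s\|^2\geq-\frac{\|K_{H_0}\|^2}{2\lambda}.$$

The two connections in \eqref{move} are unitary for $H_0$. The $(0,1)$ part of their difference is
$$-(\bp e^{s/2})e^{-s/2}=-\frac12\int_0^1e^{\theta S/2}\,\bp s\,d\theta .$$
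By the Cauchy--Schwarz inequality and \eqref{conv}, its squared norm is at most
$$\frac14\int_X\tr\big(s(K_H-K_{H_0})\big)\leq-\frac14\int_X\tr(sK_{H_0}).$$
The $(1,0)$ part has the same norm, and \eqref{move} follows.
\end{proof}

We next vary the holomorphic structure, keeping $H_0$ fixed. On a Riemann surface, $\bp+a$ is a holomorphic structure for every $a\in\Omega^{0,1}(\End E)$. For $\lambda=0$, the identity in the next proposition is the classical formula for the K\"ahler form on the moduli space of stable bundles (compare \cite{Do87}).

\begin{prop}\label{levi}
Let $a\in\Omega^{0,1}(\End E)$. For $z\in\mathbb C$, let $H_z=H_0h_z$ solve \eqref{UY} for the holomorphic structure $\bp+za$, and let $u(z)$ be the corresponding value of $\mathcal M$. Put $\zeta=h_z^{-1}\partial_zh_z|_{z=0}$ and $b=a-\bp\zeta$. Then $\zeta$ and $b$ are complex linear in $a$, and at $z=0$
\begin{equation*}
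\begin{split}
\partial_z\partial_{\bar z}u+\|a\|^2_{H_0}
&=\|b\|_H^2+\lambda\int_X\Big\langle\frac{S}{e^S-1}\zeta,\zeta\Big\rangle_H\\
&\geq\|b\|_H^2+\lambda\|\zeta\|_\flat^2 .
\end{split}
\end{equation*}
\end{prop}

\begin{proof}
Linearity follows from the smooth dependence in Proposition \ref{exist}. For a fixed metric $H$, the Chern connection of $\bp+za$ is $\nabla_H+za-\bar za^{*H}$. Since $H_z$ is a critical point, we may compute $\partial_zu$ with $s$ held fixed. Integrating by parts and using $\frac{d}{d\theta}\partial_{H_\theta}=\partial_{H_\theta}s$, we get, for every $z$,
$$\partial_zu=\int_0^1\!\!\int_X\ii\tr(s\,\partial_{H_\theta}a)\,d\theta
=-\int_X\ii\tr\big((\partial_H-\partial_{H_0})\wedge a\big).$$
At $z=0$ we have $h^{-1}\partial_{\bar z}h=\zeta^{*H}$. Hence
$$\partial_{\bar z}(\partial_H)=-a^{*H}+\partial_H(\zeta^{*H})=-b^{*H},\qquad
\partial_{\bar z}(\partial_{H_0})=-a^{*H_0},$$
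and therefore
\begin{equation}\label{second}
\partial_z\partial_{\bar z}u=\int_X\langle a,b\rangle_H-\|a\|^2_{H_0}.
\end{equation}

Now differentiate \eqref{UY}. We have
$$\partial_zF_H=\partial_Ha+\bp\partial_H\zeta=\partial_Hb+[F_H,\zeta],\qquad
\partial_zs=\frac{S}{1-e^{-S}}\zeta .$$
Since $\ii\Lambda_\omega\partial_Hb=-\bp^{*H}b$ and $[K_H,\zeta]=-\lambda S\zeta$, it follows that
$$0=\partial_z(K_H+\lambda s)=-\bp^{*H}b+\lambda\frac{S}{e^S-1}\zeta .$$
With $a=0$, the same computation gives the linearization used above. Substituting $a=b+\bp\zeta$ in \eqref{second} proves the identity. The inequality holds because $t/(e^t-1)\geq e^{-t_+}$ for all real $t$.
\end{proof}

The last proposition is a sub-mean value inequality. What matters is that the constant $m-\frac12$ is smaller than the degree $m$.

\begin{prop}\label{mean}
There is $m_0=m_0(X)$ such that the following holds for $m\geq m_0$. Let $L$ be a holomorphic line bundle of degree $m$ with a metric of constant curvature. Let $V$ be a Hermitian holomorphic bundle whose curvature satisfies $K_V\leq R$, for a continuous endomorphism $R\geq0$. Then for every $\Phi\in H^0(X,V\otimes L)$ and $x\in X$,
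$$|\Phi(x)|^2\leq\frac{m-\frac12}{\Vol(X)}\|\Phi\|^2+C\int_X\big(1+|\log d(x,\cdot)|\big)\langle R\Phi,\Phi\rangle,$$
where $C$ depends only on $X$ and $m$.
\end{prop}

\begin{proof}
Identify an embedded geodesic disc centered at $x$ with $\{|z|<\sigma\}$ in the Poincar\'e disc, where $\sigma\in(0,1)$ depends only on $X$. There $\omega=4(1-|z|^2)^{-2}\,d\operatorname{Re}z\wedge d\operatorname{Im}z$. Since $K_L=2\pi m/\Vol(X)$, the bundle $L$ has a holomorphic frame $e$ on this disc with $|e|^2=(1-|z|^2)^\alpha$, where $\alpha=m/(g-1)$.

Write $\Phi=\phi\otimes e$. By \eqref{boch} and Green's formula, for $0<t<\sigma$,
$$|\phi(0)|^2\leq\frac1{2\pi}\int_0^{2\pi}|\phi(te^{\ii\vartheta})|^2d\vartheta
+\frac1\pi\int_{|z|<t}\log\frac{t}{|z|}\,\langle R\phi,\phi\rangle .$$
Average this over $t=|z|$ against the measure $(1-|z|^2)^\alpha\omega$ on $\{|z|<\sigma\}$. For $\alpha>1$ this measure has mass $4\pi\big(1-(1-\sigma^2)^{\alpha-1}\big)/(\alpha-1)$. We obtain the stated inequality with $m-\frac12$ replaced by
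$$\frac{m-(g-1)}{1-(1-\sigma^2)^{\alpha-1}}.$$
The denominator tends to $1$ exponentially fast in $m$, and $g-1\geq1$. So this number is at most $m-\frac12$ for large $m$.
\end{proof}

\section{Proof of theorem 1.1}

In this section $C$ denotes positive constants which depend only on $X$ and on auxiliary choices made once and for all on $X$. They never depend on $r$, $\rho$, $\delta$, or on the parameter $\tau$ introduced below.

\begin{proof}
We shall find $\delta_0\in(0,1/e)$, depending only on $X$, for which the following holds.

\medskip
\noindent$(\ast)$ \emph{If $\df(\rho)\leq\delta\leq\delta_0$, then there is $\rho'\in U(r)^{2g}$ with $\df(\rho')\leq\delta/2$ and $\dist(\rho,\rho')\leq C\sqrt\delta\log(1/\delta)$.}
\medskip

This implies the theorem. Indeed, for $\delta\leq\delta_0$ apply $(\ast)$ successively with $\delta,\delta/2,\delta/4,\dots$. The distances have sum at most $C\sqrt\delta\log(1/\delta)$, so the tuples converge, and the limit has defect zero. For $\delta>\delta_0$, take the trivial representation and enlarge $C_g$.

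The proof of $(\ast)$ has four steps. Throughout, we put
$$\lambda=\delta^2,\qquad \ell=\log(1/\delta)\geq1 .$$

\medskip
\paragraph{Step 1:} We construct an approximately flat bundle and a family of perturbations of its holomorphic structure.

Fix piecewise smooth loops $\gamma_1,\dots,\gamma_{2g}$ at a point $x_0$ which represent $a_1,b_1,\dots,a_g,b_g$ and cut $X$ into a polygon. Fix a closed coordinate disc $\mathbb D$ in the interior of the polygon, with center $p$.

Write the eigenvalues of $W=W(\rho)$ as $e^{2\pi\ii\theta_j}$ with $|\theta_j|\leq\frac12$. Then $\sum|\theta_j|\leq\frac14|W-I|_{\tr}$. Since $\det W=1$, the sum $k=\sum\theta_j$ is an integer. Changing $|k|$ of the numbers $\theta_j$ by $\pm1$, we get a Hermitian matrix $\Theta$ with
$$W=e^{2\pi\ii\Theta},\qquad \tr\Theta=0,\qquad|\Theta|_{\op}\leq\tfrac32,\qquad|\Theta|_{\tr}\leq r\delta .$$

The group $\pi_1(X\setminus\{p\})$ is free on the $\gamma_i$, so $\rho$ is the holonomy of a flat unitary bundle on $X\setminus\{p\}$. On $\mathbb D\setminus\{p\}$ its connection is $d\pm\ii\,\Theta\,d\vartheta$ in a suitable unitary frame, where $\vartheta$ is the angular coordinate. Multiply the connection matrix by a fixed cutoff function which vanishes near $p$ and equals $1$ near $\partial\mathbb D$, and use the frame to extend the bundle over $p$. We get a Hermitian bundle $(E,H_0)$ of degree zero with a unitary connection $\nabla_0$. It is flat outside $\mathbb D$ and has holonomy $\rho$ along the loops $\gamma_i$. Its curvature $K_0$ satisfies $|K_0|_{\op}\leq C_0$ and $|K_0|_{\tr}\leq Cr\delta$. Put $\bp_0=\nabla_0^{0,1}$.

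Cover $X$ by geodesic discs $U_1,\dots,U_N$ of a small radius $\varrho$, with multiplicity bounded independently of $\varrho$. On $U_k$ choose a radial frame of $E$, a radial frame $\bar e_k$ of $\Lambda^{0,1}$, and a function $\chi_k\in C_c^\infty(U_k)$ with $\int\chi_k=1$ and $0\leq\chi_k\leq C\varrho^{-2}$. For $T=(T_k)\in\mathbb T:=M_r(\mathbb C)^N$, define
$$\iota(T)=\sum_k\chi_kT_k\,\bar e_k\in\Omega^{0,1}(\End E),$$
where $T_k$ is read in the frame on $U_k$. We give $\mathbb T$ the Hilbert--Schmidt inner product. The adjoint $\iota^*$ sends a form $\phi$ to the $\chi_k$-averages of its matrices on the discs $U_k$.

Poincar\'e's inequality on each $U_k$ and the Weitzenb\"ock formula give
\begin{gather*}
\|\phi\|^2\leq C\varrho^2\big(\|\nabla_0\phi\|^2+\|\phi\|^2\big)+C|\iota^*\phi|^2,\\
\|\nabla_0\phi\|^2\leq2\|\bp_0^*\phi\|^2+C\|\phi\|^2 ,
\end{gather*}
with $C$ independent of $\varrho$. We now fix $\varrho$ so small that these inequalities imply $\|\phi\|\leq C(\|\bp_0^*\phi\|+|\iota^*\phi|)$.

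Let $\mathcal B=\{T\in\mathbb T:|T_k|_{\op}<\delta\text{ for all }k\}$. For $T\in\mathcal B$, put $\bp_T=\bp_0+\iota(T)$, and let $\nabla_T$ and $K_T$ be the Chern connection and curvature of $(\bp_T,H_0)$. Both $\iota(T)$ and $\nabla_0\iota(T)$ have operator norm at most $C\delta$. So, for $\delta_0$ small,
\begin{equation}\label{KT}
|\nabla_T-\nabla_0|_{\op}\leq C\delta,\qquad|K_T|_{\op}\leq C_1:=C_0+1,\qquad|K_T|_{\tr}\leq Cr\delta,
\end{equation}
and $\|\phi\|\leq C(\|\bp_T^*\phi\|+|\iota^*\phi|)$.

The last inequality says that $\bp_T\bp_T^*+\iota\iota^*\geq C^{-1}$. Given a bounded measurable $(0,1)$-form $a$, solve $(\bp_T\bp_T^*+\iota\iota^*)\phi=a$, and put $Y=\iota^*\phi$ and $\xi=\bp_T^*\phi$. This gives a decomposition, linear in $a$,
\begin{equation}\label{dec}
a=\iota(Y)+\bp_T\xi,\qquad|Y|+\|\xi\|_{H_0}\leq C\|a\|_{H_0}.
\end{equation}
By elliptic regularity $\xi$ lies in $W^{1,p'}$ for all $p'<\infty$, so it is continuous.

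\medskip
\paragraph{Step 2:} We choose $T$ by a maximum principle.

For $T\in\mathcal B$, let $u(T)$ be the value of $\mathcal M$ at the solution of \eqref{UY} for $(\bp_T,H_0)$. By Proposition \ref{exist} and \eqref{KT}, $u$ is smooth and $-Cr/\lambda\leq u\leq0$. Put $Z_k=T_k/\delta$ and
$$\beta(T)=-\sum_k\log\det(I-Z_k^*Z_k).$$
This function is nonnegative, vanishes at $0$, and tends to $+\infty$ at the boundary of $\mathcal B$. Hence $u-\lambda^{-2}\beta$ attains its maximum at some $T\in\mathcal B$. Comparing with the value at $0$ gives $\beta(T)\leq C\lambda r$.

From now on we fix this $T$. We write $\bp=\bp_T$, and $H=H_0e^s$ denotes the corresponding solution of \eqref{UY}.

The Levi form of $\beta$ at $T$ is $\delta^{-2}\langle PY,Y\rangle$, where
$$(PY)_k=(I-Z_kZ_k^*)^{-1}\,Y_k\,(I-Z_k^*Z_k)^{-1}.$$
The operator $P$ on $\mathbb T$ satisfies
\begin{equation}\label{P}
P\geq1,\qquad\log\det P=2r\beta(T)\leq C\lambda r^2 .
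\end{equation}
At the maximum, the Levi form of $u$ is at most $\lambda^{-2}$ times that of $\beta$. Apply Proposition \ref{levi} with $a=\iota(Y)$. We obtain smooth $\zeta(Y)$ and $b(Y)$, linear in $Y\in\mathbb T$, such that
\begin{equation}\label{KS}
\iota(Y)=b(Y)+\bp\zeta(Y),\qquad\|b(Y)\|_H^2+\|\zeta(Y)\|_\flat^2\leq C\lambda^{-4}\langle PY,Y\rangle .
\end{equation}

\medskip
\paragraph{Step 3:} We show that the metric $H$ does not degenerate. Precisely, we prove that
\begin{equation}\label{tail}
\int_X\tr\big(|s|-C\ell^2\big)_+\leq C\lambda r,
\end{equation}
where in this formula $|s|$ is the operator absolute value.

Let $V=\End(E)$. Its curvature for the metric $H$ is $-\lambda S$, and $|\lambda S|_{\op}\leq2C_1$ by \eqref{c0}. Put $d\nu=\omega/\Vol(X)$. For $\tau\geq0$, let $n_\tau(x)$ be the number of eigenvalues of $S(x)$ greater than $\tau$, and set
$$I(\tau)=\int_X\tr(S-\tau)_+\,d\nu,\qquad n(\tau)=\int_Xn_\tau\,d\nu .$$
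The main estimate is
\begin{equation}\label{ode}
I(\tau)\leq C\ell\,n(\tau)+C\lambda r^2\qquad\text{for all }\tau\geq0 .
\end{equation}

Fix an integer $m\geq m_0$ with $2\pi m/\Vol(X)\geq2C_1+2$. Call $(x_1,\dots,x_m)\in X^m$ \emph{separated} if the mutual distances of the points are at least $\varrho_1$. We fix $\varrho_1$ below the injectivity radius and so small that, given the position of any one point, the other points fail to form a separated tuple with it with $\nu$-probability at most $1/(4m)$.

Let $(x_i)$ be separated, and put $D=\sum x_i$. Give $L=\mathcal O(D)$ the metric of constant curvature in which the canonical section $1_D$ has $\log|1_D|$ of mean zero. By the Green function formula for this metric, $|1_D|$ is comparable to $\prod_id(x_i,\cdot)$, with constants independent of the points.

Let $\mathcal W\subset\bigoplus_iV_{x_i}$ be spanned by the eigenvectors of the operators $S(x_i)$ with eigenvalue greater than $\tau$. Its dimension is $q=\sum_in_\tau(x_i)$. Determinants of Hermitian forms on $\mathcal W$ are taken relative to $|\cdot|^2_{H_0}$. We claim that
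\begin{equation}\label{points}
\sum_i\tr\big(S(x_i)-\tau\big)_+\leq\big(m-\tfrac12\big)I(\tau)+C\ell q+C\lambda r^2 .
\end{equation}
This is trivial if $q=0$, so assume $q>0$.

\smallskip
\emph{(a) Holomorphic sections attached to $\mathcal W$.}
Let $z_i$ be a Poincar\'e disc coordinate centered at $x_i$. Let $\eta_i$ be a standard cutoff function, equal to $1$ near $x_i$ and supported within distance $\varrho_1/3$ of it. For $v=(v_i)\in\mathcal W$, extend $v_i$ to a section $\tilde v_i$ by radial parallel transport for $\nabla_T$, and put
$$p_v=\sum_i\eta_i\,\tilde v_i/z_i .$$
We have $|\bp\tilde v_i|_{H_0}\leq C|z_i||v_i|_{H_0}$. So the form $a_v=\bp p_v$ on $X\setminus D$ is bounded, and $|a_v|_{H_0}\leq C|v|_{H_0}$. Decompose $a_v=\iota(Y_v)+\bp\xi_v$ by \eqref{dec}, and put
$$\phi_v=p_v-\xi_v-\zeta(Y_v),\qquad b_v=b(Y_v).$$
By \eqref{KS}, $\bp\phi_v=b_v$ on $X\setminus D$. Near $x_i$, the section $f=z_i\phi_v$ is continuous, has value $v_i$ at $x_i$, and satisfies $\bp f=z_ib_v$. It is therefore smooth, and $\phi_v\otimes1_D$ is a smooth section of $V\otimes L$.

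Now use a radial frame at $x_i$ for $\nabla_H$. In it, $\partial f/\partial\bar z_i$ has norm at most $C|z_i|(|b_v|_H+|f|_H)$. The Cauchy--Pompeiu formula for $\eta_if$ gives
\begin{equation}\label{res}
|v|_H^2\leq C\big(\|\phi_v\otimes1_D\|_H^2+\|b_v\|_H^2\big).
\end{equation}

By the choice of $m$, the curvature of $V\otimes L$ for the metric $H$ is at least $2$, while the canonical bundle of $X$ has curvature $1$. By the Bochner--Kodaira inequality, the solution $\Psi_v$ of $\bp\Psi_v=b_v\otimes1_D$ of minimal norm exists and satisfies $\|\Psi_v\|_H\leq C\|b_v\|_H$. Thus
$$\Phi_v=\phi_v\otimes1_D-\Psi_v\in H^0(X,V\otimes L),$$
and $\Phi_v$ is linear in $v$. Define three positive Hermitian forms on $\mathcal W$:
\begin{align*}
Q_0(v)&=|v|^2_{H_0}+\|b_v\|_H^2+\|\Phi_v\|_\flat^2,\\
Q(v)&=\|\Phi_v\|_H^2+\lambda^{-1}Q_0(v),\\
Q'(v)&=\|\Phi_v\|_\flat^2+\lambda^{-1}Q_0(v).
\end{align*}

\smallskip
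\emph{(b) The determinants of $Q$ and $Q'$.}
By \eqref{res}, $Q(v)\geq C^{-1}|v|_H^2$. Hence
\begin{equation}\label{low}
\log\det Q\geq\sum_i\tr\big(S(x_i)-\tau\big)_++\tau q-Cq .
\end{equation}
The norm $|\cdot|_\flat$ is dominated by both $H_0$ and $H$, so
$$\|\Phi_v\|_\flat\leq C\big(|v|_{H_0}+\|\xi_v\|_{H_0}+\|\zeta(Y_v)\|_\flat+\|b_v\|_H\big).$$
Together with \eqref{dec} and \eqref{KS}, this gives
$$Q'(v)\leq2\lambda^{-1}Q_0(v)\leq C\lambda^{-5}\big(|v|_{H_0}^2+\langle(P-1)Jv,Jv\rangle\big),$$
where $J:\mathcal W\to\mathbb T$ is a multiple of $v\mapsto Y_v$ of norm at most one. We have
$$\det\big(1+J^*(P-1)J\big)=\det\big(1+(P-1)^{1/2}JJ^*(P-1)^{1/2}\big)\leq\det P .$$
So, by \eqref{P},
\begin{equation}\label{up}
\log\det Q'\leq C\ell q+C\lambda r^2 .
\end{equation}

\smallskip
\emph{(c) Comparison of the two determinants.}
Choose a $Q$-orthonormal basis $w_1,\dots,w_q$ of $\mathcal W$ which is orthogonal for $Q'$, and write $\Phi_j=\Phi_{w_j}$. Since $Q(w_j)=1$, the number
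$$Q'(w_j)=\int_X\langle e^{-S_+}\Phi_j,\Phi_j\rangle_H+\lambda^{-1}Q_0(w_j)$$
is the integral of $e^{-t}$ against a probability measure on $[0,\infty)$ whose mean is $\int_X\langle S_+\Phi_j,\Phi_j\rangle_H$. Apply Jensen's inequality, and use $S_+\leq\tau+(S-\tau)_+$ and $\|\Phi_j\|_H\leq1$. We get
\begin{equation}\label{jensen}
\log\det Q-\log\det Q'\leq\tau q+\int_X\sum_j\langle(S-\tau)_+\Phi_j,\Phi_j\rangle_H .
\end{equation}

To estimate the integral, apply Proposition \ref{mean} to $(V,H)$ with $R=\lambda S_-$. On the negative eigenspaces of $S$ the metrics $H$ and $|\cdot|_\flat$ agree, so $\langle R\Phi,\Phi\rangle_H\leq2C_1|\Phi|_\flat^2$. With $\kappa=(m-\frac12)/\Vol(X)$, we obtain
$$|\Phi_v(x)|_H^2\leq\kappa\,Q(v)+G_x(v),\qquad
G_x(v):=C\int_X\big(1+|\log d(x,\cdot)|\big)|\Phi_v|_\flat^2 .$$
The forms $G_x$ are nonnegative, and $\int_XG_x(v)\leq C\|\Phi_v\|_\flat^2\leq C\lambda\,Q(v)$.

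Let $e_x:(\mathcal W,Q)\to((V\otimes L)_x,H)$ be the map $v\mapsto\Phi_v(x)$. The pointwise inequality says that $e_x^*e_x-\kappa\leq G_x$. The operators $e_xe_x^*$ and $e_x^*e_x$ have the same nonzero eigenvalues, so
$$\tr(e_xe_x^*-\kappa)_+=\tr(e_x^*e_x-\kappa)_+\leq\sum_jG_x(w_j).$$
Since $|S|_{\op}\leq C/\lambda$, the integrand in \eqref{jensen} satisfies
$$\tr\big((S-\tau)_+\,e_xe_x^*\big)\leq\kappa\tr(S-\tau)_++\frac C\lambda\sum_jG_x(w_j).$$
Its integral is therefore at most $(m-\frac12)I(\tau)+Cq$. Combining this with \eqref{low}, \eqref{up} and \eqref{jensen}, the terms $\tau q$ cancel and we obtain \eqref{points}.

\smallskip
\emph{(d) Averaging.}
Integrate \eqref{points} over the separated tuples against $\nu^{\otimes m}$. By the choice of $\varrho_1$, the left side gives at least $(m-\frac14)I(\tau)$. The right side gives at most $(m-\frac12)I(\tau)+C\ell\,n(\tau)+C\lambda r^2$. This proves \eqref{ode}.

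The function $I$ is Lipschitz, $I'=-n$ almost everywhere, and $n\leq r^2$. So \eqref{ode} gives first $I(0)\leq C\ell r^2$, and then, by integration,
$$I(\tau)\leq C\ell r^2e^{-\tau/(C\ell)}+C\lambda r^2 .$$
Since $\lambda=e^{-2\ell}$, there is $\tau_0\leq C\ell^2$ with $I(\tau_0)\leq C\lambda r^2$. Put $\bar s=\frac1r\tr s$. By convexity,
$$\sum_i\big(|s_i-\bar s|-\tau_0\big)_+\leq\frac1r\sum_{i,j}\big(|s_i-s_j|-\tau_0\big)_+=\frac2r\tr(S-\tau_0)_+ .$$
Finally, $\frac12\Delta\bar s=\frac1r\tr(K_T-K_H)$ is bounded by $2C_1$, and $\int_X\bar s=0$ by \eqref{UY} because $\deg E=0$. Hence $|\bar s|\leq C$, and \eqref{tail} follows.

\medskip
\paragraph{Step 4:} We read off the new tuple $\rho'$.

The connection $\nabla'=e^{s/2}\circ\nabla_H\circ e^{-s/2}$ is unitary for $H_0$, and its curvature is $K'=-\lambda s$. By \eqref{tail}, we can write $s=s'+s''$ with $|s'|_{\op}\leq C\ell^2$ and $\int_X|s''|_{\tr}\leq C\lambda r$. Using \eqref{KT}, we find
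\begin{equation}\label{newK}
\int_X|K'|_{\tr}\leq C\lambda\ell^2r,\qquad\Big|\int_X\tr(sK_T)\Big|\leq C\delta\ell^2r .
\end{equation}
The second estimate, together with \eqref{move} and \eqref{KT}, gives
\begin{equation}\label{close}
\|\nabla'-\nabla_0\|^2\leq C\delta\ell^2r .
\end{equation}

To restrict this estimate to curves, we move the loops slightly. Fix finitely many real vector fields $X_j$ which span every tangent space of $X$, and let $\varphi_y$ be the time one flow of $\sum y_jX_j$. Let $y$ range over a small ball centered at $0$. If the ball is small enough, the loops $\varphi_y\gamma_i$ stay outside $\mathbb D$, and for every $x$ the map $y\mapsto\varphi_y(x)$ is a submersion which sends Lebesgue measure to a measure bounded by $C\omega$. By \eqref{close} and Fubini's theorem, there is $y$ with
$$\sum_i\int_{\varphi_y\gamma_i}|\nabla'-\nabla_0|^2\leq C\delta\ell^2r,$$
the integrals being taken with respect to arc length.

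Since $\nabla_0$ is flat outside $\mathbb D$, its holonomy along the loops $\varphi_y\gamma_i$ is $\rho$, in a suitable unitary basis of the fiber at $\varphi_y(x_0)$. Let $\rho'$ be the holonomy of $\nabla'$ along the same loops, in the same basis. The parallel transports of two unitary connections along a curve differ, in Hilbert--Schmidt norm, by at most the integral of the norm of their difference. Hence
$$\dist(\rho,\rho')\leq C\sqrt\delta\,\ell .$$

The matrix $W(\rho')$ is the holonomy of $\nabla'$ around the boundary of the polygon cut out by these loops. Contract the boundary across the polygon. The derivative of the holonomy along the contraction is an integral of the curvature multiplied on both sides by unitary matrices. Hence $|W(\rho')-I|_{\tr}\leq\int_X|K'|_{\tr}$. By \eqref{newK},
$$\df(\rho')\leq C\delta^2\ell^2,$$
which is at most $\delta/2$ if $\delta_0$ is small. This proves $(\ast)$ and the theorem.
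\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\df(\rho)\leq\|W(\rho)-I\|_{(p)}$ for every $p\geq1$. If $Y$ is a difference of two unitary matrices, then $\|Y\|_{(p)}\leq\|Y\|_{(2)}$ for $p\leq2$, and $\|Y\|_{(p)}\leq2\|Y\|_{(2)}^{2/p}$ for $p\geq2$. So Theorem \ref{main} gives stability for all $1\leq p<\infty$.

Given a homomorphism to the unitary group of a tracial ultraproduct, represent the images of the generators by sequences of unitary matrices. The defects of these tuples tend to zero along the ultrafilter. Theorem \ref{main} replaces them by representations which define the same homomorphism, and the statement about traces follows.
\end{proof}

We end by checking that the exponent is optimal. Take $Y_1,Y_2\in\mathfrak{su}(2)$ with $[Y_1,Y_2]\neq0$, and put $\rho_t=(e^{tY_1},e^{tY_2},I,\dots,I)$. Then $\|W(\rho_t)-I\|_{(2)}=O(t^2)$. If $\dist(\rho_t,\rho')\leq ct$ with $c$ and $t$ small, then $\rho'=(e^{tY_1'},\dots,e^{tY'_{2g}})$, where $(Y'_j)$ is within $O(c)$ of $(Y_1,Y_2,0,\dots,0)$. Hence
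$$W(\rho')=I+t^2\big([Y_1,Y_2]+O(c)\big)+O(t^3)\neq I .$$
So for some fixed $c>0$ and all small $t$, the tuple $\rho_t$ is at distance at least $ct$ from every representation.

\end{document}
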